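\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Roth's theorem in families of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the theorems of Roth and Schmidt depend on the algebraic number being approximated. Firstly, we show that all but $O(H^{d+1-c})$ real algebraic numbers $\alpha$ of degree $d$ and height at most $H$ satisfy $|\alpha-p/q|\ge H^{-C}q^{-2-\eps}$ for every fraction with $q\le\exp\exp(H^{c})$. The positive constants $c$ and $C$ are effective and depend only on $d$ and $\eps$. We prove the corresponding form of Schmidt's theorem too. Secondly, we obtain a gap principle with no upper limit on the denominators: in a long block of consecutive values of an algebraic function, only a bounded number can have exceptional approximations of comparable logarithmic height. The proofs rest on an auxiliary function of two variables, found by the pigeonhole principle, whose Taylor coefficients at the integer points of the diagonal are rational.
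\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic question in Diophantine approximation is how closely an algebraic number can be approached by rationals. For a fixed number the correct exponent has long been known. This paper concerns what happens when the number varies, and we start by recalling the classical results. Throughout, the height $H(A)$ of a polynomial $A$ is the largest absolute value of its coefficients. The height $H(\alpha)$ of an algebraic number is the height of its minimal polynomial over $\Z$.

The following theorem is due to Roth \cite{Roth}.

\begin{theorem}\label{roth}
Let $\alpha$ be a real algebraic number of degree $d\ge2$ and let $\eps>0$. Then only finitely many fractions $p/q$ satisfy
\begin{equation}\label{eq:roth}
\Big|\alpha-\frac pq\Big|\le q^{-2-\eps}.
\end{equation}
\end{theorem}

Schmidt \cite{Schmidt} extended this to linear forms. We state his result for powers of a single number.

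\begin{theorem}\label{schmidt}
Let $\alpha$ and $\eps$ be as above and let $1\le m<d$. Then the inequality
\begin{equation}\label{eq:schmidt}
|A(\alpha)|\le H(A)^{-m-\eps},\qquad A\in\Z[T]\setminus\{0\},\quad \deg A\le m,
\end{equation}
has only finitely many solutions.
\end{theorem}

By Dirichlet's theorem the exponents $2$ and $m$ cannot be lowered. However, the proofs give no bound for the solutions in terms of $\alpha$. It is natural to expect a polynomial bound, which for Theorem~\ref{roth} amounts to the inequality
\begin{equation}\label{eq:conj}
\Big|\alpha-\frac pq\Big|\ge H^{-C}q^{-2-\eps},\qquad C=C(d,\eps),
\end{equation}
for all $p/q$ and all $H\ge\max\{2,H(\alpha)\}$. This is open in every degree $d\ge3$. For cubic numbers, Badziahin \cite{Bad} studies the admissible exponents under the $abc$ conjecture.

The unconditional results in this direction are of three kinds. Firstly, there are effective bounds. Feldman \cite{Fel} obtained one for every $\alpha$ of degree $d\ge3$, with an exponent only slightly below Liouville's exponent $d$. Much better exponents are known for special numbers, by the hypergeometric method \cite{Baker} and by the Thue--Siegel principle \cite{Bom}. Chudnovsky \cite{Chu} treats values of algebraic power series with rational coefficients at rational points very near the origin. Amoroso, Masser and Zannier \cite{AMZ} give bounds with explicit dependence on the parameter in certain pencils. None of these results reaches the exponent $2+\eps$ for a typical algebraic number.

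Secondly, the number of solutions of \eqref{eq:roth} and \eqref{eq:schmidt}, or of subspaces containing them, can be bounded \cite{DR,EF}. The target may also move, provided that it stays in a fixed number field \cite{Voj,RV}. These theorems compare several approximations to elements of one field. They leave open the possibility that every $\alpha$ of height at most $H$ has one large solution.

Thirdly, one can average over $\alpha$ by counting the algebraic numbers near each fraction. This works only while $q$ is bounded by a power of $H$, since beyond that there are more fractions than algebraic numbers. A similar limit appears in recent work of Faye \cite{Faye} on Thue equations, whose solutions are approximations with exponent $d$. It is shown there that almost all forms of height at most $H$ fail to represent a given non-zero integer with variables of size at most $H^d/(\log H)^d$.

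Thus even the following averaged form of \eqref{eq:conj} lies beyond these methods.

\begin{problem}\label{prob}
Consider the real algebraic numbers of degree $d$ and height at most $H$ for which \eqref{eq:schmidt} has a solution with $Q\le H(A)\le Q^2$. Is there a constant $C=C(d,\eps)$ such that their proportion tends to zero as $H\to\infty$, uniformly for all $Q\ge H^C$?
\end{problem}

We answer Problem~\ref{prob} affirmatively, with a power saving, for all $d$, $m$ and $\eps$. We deduce \eqref{eq:conj}, and its analogue for Theorem~\ref{schmidt}, for almost all $\alpha$ in a doubly exponential range.

\section{Approximation in families: new results}\label{sec:results}

From now on $d\ge2$, $e\ge1$ and $1\le m<d$ are integers and $0<\eps\le1$. All constants in this section are effectively computable. Recall that the number of real algebraic numbers of degree $d$ and height at most $H$ is of order $H^{d+1}$. We begin with the uniform counterparts of Theorems~\ref{roth} and~\ref{schmidt}.

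\begin{theorem}\label{mainroth}
There are $c,C>0$, depending only on $d$ and $\eps$, with the following property. For every $H\ge2$, all but at most $CH^{d+1-c}$ real algebraic numbers $\alpha$ of degree $d$ and height at most $H$ satisfy
\[
\Big|\alpha-\frac pq\Big|\ge H^{-C}q^{-2-\eps}
\]
for all integers $p,q$ with $1\le q\le\exp\exp(H^c)$.
\end{theorem}

\begin{theorem}\label{mainschmidt}
There are $c,C>0$, depending only on $d$ and $\eps$, with the following property. For every $H\ge2$, all but at most $CH^{d+1-c}$ real algebraic numbers $\alpha$ of degree $d$ and height at most $H$ satisfy
\[
|A(\alpha)|\ge H^{-C}H(A)^{-m-\eps}
\]
for all non-zero $A\in\Z[T]$ with $\deg A\le m$ and $H(A)\le\exp\exp(H^c)$.
\end{theorem}

It is enough to average over a single parameter. In the next statement $Q$ has no upper limit.

\begin{theorem}\label{family}
There are $c,C>0$, depending only on $d$, $e$ and $\eps$, with the following property. Let $H\ge2$ and $Q\ge H^C$. Let $F\in\Z[Z,T]$ be irreducible over $\C$, with $\deg_TF=d$, $\deg_ZF\le e$ and $H(F)\le H$. Then there are at most $CH^{1-c}$ integers $|n|\le H$ such that $F(n,T)$ has a real root $\alpha$ for which \eqref{eq:schmidt} has a solution with $Q\le H(A)\le Q^2$.
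\end{theorem}

This settles Problem~\ref{prob}.

\begin{corollary}\label{window}
There are $c,C>0$, depending only on $d$ and $\eps$, such that for all $H\ge2$ and $Q\ge H^C$, at most $CH^{d+1-c}$ real algebraic numbers of degree $d$ and height at most $H$ admit a solution of \eqref{eq:schmidt} with $Q\le H(A)\le Q^2$.
\end{corollary}

\begin{proof}
Write the minimal polynomial as $\varphi(T)+n$, where $\varphi(0)=0$. There are at most $(2H+1)^d$ choices of $\varphi$. For each of them $F=\varphi(T)+Z$ is irreducible over $\C$, and Theorem~\ref{family} applies.
\end{proof}

\begin{remark}
Some lower bound for $Q$ is needed in Theorem~\ref{family}. For $F=T^3-Z^3-1$ and any $n\ge1$, the polynomial $A=T-n$ solves \eqref{eq:schmidt} with $m=1$. Irreducibility over $\C$ excludes constant families such as $F=T^3-2$, for which the statement would be an effective form of Theorem~\ref{roth}.
\end{remark}

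All of the above comes from a local statement. The classical gap principle says that one real number cannot have many exceptional approximations of comparable logarithmic height. We show that a whole block of neighbouring algebraic numbers behaves in the same way, although its members will in general generate different fields.

\begin{definition}
Given $F\in\Z[Z,T]$ and $Q\ge1$, call an integer $n$ \emph{$Q$-exceptional} if there are a real root $\alpha$ of $F(n,T)$ and a non-zero $A\in\Z[T]$ such that
\[
\deg A\le m,\qquad H(A)\le Q,\qquad |A(\alpha)|\le Q^{-m-\eps}.
\]
\end{definition}

\begin{theorem}[Gap principle for families]\label{gap}
Let $0<\eta\le1$. There are $c,C>0$, depending only on $d$, $e$, $\eps$ and $\eta$, with the following property. Let $H\ge C$. Let $F\in\Z[Z,T]$ be irreducible over $\C$ and monic of degree $d$ in $T$, with $\deg_ZF\le e$ and $H(F)\le H$. Suppose that the discriminant $\Delta\in\Z[Z]$ of $F$ with respect to $T$ has no complex zero in the disc $|z|\le H^\eta$. Then for every $Q\ge H^C$, at most $C$ integers $n$ with $|n|\le H^c$ are $Q$-exceptional.
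\end{theorem}

Here is a concrete case, which is effective at all heights.

\begin{corollary}
There are $c,C>0$, depending only on $d$ and $\eps$, with the following property. For every integer $n\ge C$ and every $Q\ge n^C$, at most $C$ integers $k\in[n,n+n^c]$ admit a fraction $p/q$ with
\[
1\le q\le Q,\qquad |k^{1/d}-p/q|\le Q^{-2-\eps}.
\]
\end{corollary}

\begin{proof}
Take $F=T^d-n-Z$, $H=n$, $\eta=1/2$ and $m=1$. If $C$ is large, then $A=qT-p$ satisfies $H(A)\le nQ$ and $|A(k^{1/d})|\le Q^{-1-\eps}\le(nQ)^{-1-\eps/2}$. Now apply Theorem~\ref{gap} with $nQ$ and $\eps/2$ in place of $Q$ and $\eps$.
\end{proof}

\begin{remark}
We do not prove \eqref{eq:conj} in full. Theorem~\ref{mainroth} has an exceptional set and an upper limit on $q$. The limit arises because Theorem~\ref{gap} allows each member of a block to be exceptional in a different range $[Q,Q^2]$, and there are about $H^c$ such ranges below $\exp\exp(H^c)$.
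\end{remark}

\begin{remark}
The proof uses several classical ideas. Differentiating an auxiliary function, and controlling its zeros by a Wronskian, goes back to Siegel \cite{Sie}. Bounding the number of special points by forcing a zero of high order at each of them is the scheme of the Schneider--Lang theorem \cite{Lang}. The use of extra variables to reach Roth's exponent is adapted from the graded Pad\'e approximations of Chudnovsky \cite{Chu}; see also Osgood \cite{Osg} and Fischler and Rivoal \cite{FR}. Pad\'e constructions need a point at which the functions have rational Taylor coefficients, and we have no such point. We therefore make Taylor coefficients small instead of zero. We also let the target $\alpha(w)$ depend on one variable while differentiating in another.
\end{remark}

\section{Auxiliary notions and results}\label{sec:aux}

In \S\S\ref{sec:aux}--\ref{sec:gap} we fix $F$ as in Theorem~\ref{gap} and put $R=H^\eta$. Implied constants depend only on $d,e,\eps,\eta$, unless stated otherwise. We assume that $H\ge C$ and $Q\ge H^C$, where $C$ is chosen last and is large in terms of all implied constants.

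The roots of $F(z,T)$ are holomorphic functions $\alpha_1(z),\dots,\alpha_d(z)$ on an open disc $U$ centred at $0$ that contains $\{|z|\le R\}$. They are distinct at every point of $U$. Since $F$ is monic,
\begin{equation}\label{eq:rootsize}
|\alpha_i(z)|\le H^{O(1)}\qquad(|z|\le R).
\end{equation}
The map $f(z)\mapsto\overline{f(\bar z)}$ permutes these functions. Hence a root that is real at one real point of $U$ is real at all of them. We call it a \emph{real branch}.

Let $\Omega=\Q(z,\alpha_1,\dots,\alpha_d)$ and $\Gamma=\operatorname{Gal}(\Omega/\Q(z))$. Let $K$ be the algebraic closure of $\Q$ in $\Omega$, which consists of constant functions. By standard Galois theory $\Omega\cap\C(z)=K(z)$. Therefore
\[
G:=\operatorname{Gal}(\C\Omega/\C(z))=\operatorname{Gal}(\Omega/K(z))
\]
is the normal subgroup of $\Gamma$ that acts trivially on $K$. We regard $\Gamma$ and $G$ as groups of permutations of $\{1,\dots,d\}$ and put $g=|G|\le d!$. The group $G$ is transitive, because $F$ is irreducible over $\C$.

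Let $\cY$ be the compact Riemann surface with function field $\C\Omega$. The map $z:\cY\to\mathbb P^1$ has degree $g$, and we identify $U$ with one of its sheets. Put $\cR=\C[z,\alpha_1,\dots,\alpha_d]$. Its elements have poles only above $\infty$. For an integer $j\ge0$, let $\cR(j)$ be the space of $f\in\cR$ such that $f/z^j$ has no pole above $\infty$.

\begin{lemma}\label{functions}
The following statements hold.
\begin{enumerate}
\item[(a)] Each $\alpha_i$ lies in $\cR(e)$.
\item[(b)] We have $\dim_\C\cR(j)\le gj+1$. A non-zero element of $\cR(j)$ has at most $gj$ zeros in $U$, counted with multiplicity.
\item[(c)] The derivation $\partial=\Delta(z)\,d/dz$ maps $\cR(j)$ into $\cR(j+\deg\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The roots of a monic polynomial whose coefficients are $O(|z|^e)$ as $z\to\infty$ are also $O(|z|^e)$. This gives (a). The poles of elements of $\cR(j)$ are bounded by an effective divisor of degree $gj$, which gives (b). For (c), note that $\Delta$ lies in the ideal $(F,F_T)$ of $\Z[Z,T]$. Hence
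\[
\partial\alpha_i=-F_Z(z,\alpha_i)\,\Delta(z)/F_T(z,\alpha_i)\in\cR,
\]
and $\partial$ preserves $\cR$. Finally, $d/dz$ does not increase the order of growth at a point above $\infty$.
\end{proof}

The Mahler measure $M(P)$ of a non-zero complex polynomial is the geometric mean of $|P|$ over the unit torus. It is multiplicative, and it is at most the maximum of $|P|$ on the torus. It is at least $1$ when $P$ has integer coefficients. In one variable, $M(P)\ge2^{-\deg P}H(P)$. See \cite[\S1.6]{BG}.

\begin{lemma}\label{resultant}
Let $v_0,\dots,v_m\in\C[w]$ have degree at most $J$, with $\max_iH(v_i)=1$. Then
\[
\Pi(w)=\prod_{j=1}^d\ \sum_{i=0}^mv_i(w)\alpha_j(w)^i
\]
is a non-zero polynomial and $M(\Pi)\ge H^{-O(1)}$. Here the implied constant may also depend on $J$.
\end{lemma}

\begin{proof}
Let $x\in\C^k$, with $k=(m+1)(J+1)$, be the vector of coefficients of the $v_i$. The function $\Pi$ is a resultant with respect to $T$. It is therefore a polynomial of bounded degree in $w$. Its coefficients $\pi_l(x)$ are forms of degree $d$ in $x$, with integer coefficients of size $H^{O(1)}$. These forms have no common zero other than $x=0$, since each $\alpha_j$ has degree $d>m$ over $\C(w)$.

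By Macaulay's theorem \cite{Mac}, forms of degree $d$ in $k$ variables with no non-trivial common complex zero generate an ideal containing every form of degree $k(d-1)+1$. Thus for each $i$ there are forms $q_{il}$ such that
\[
x_i^{k(d-1)+1}=\sum_lq_{il}(x)\pi_l(x).
\]
This is a soluble linear system for the coefficients of the $q_{il}$. It has bounded size, and its entries are integers of size $H^{O(1)}$. By Cramer's rule it has a solution of size $H^{O(1)}$. Choosing $i$ with $|x_i|=1$, we find that $H(\Pi)=\max_l|\pi_l(x)|\ge H^{-O(1)}$. The lemma follows.
\end{proof}

\subsection{A function of two variables}
Given $\Lambda(X,Y)=\sum_{0\le a,b<d}\lambda_{ab}X^aY^b\in\Z[X,Y]$ and $\tau\in G$, define
\[
s_\tau(w,z)=\sum_{i=1}^d\Lambda\big(\alpha_{\tau(i)}(w),\alpha_i(z)\big)\qquad(w,z\in U).
\]
Write $s=s_\tau$ when $\tau$ is the identity.

The Vandermonde matrix of $\alpha_1(0),\dots,\alpha_d(0)$ is invertible. Hence the matrices
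\[
\Big(\sum_i\alpha_{\tau(i)}(0)^a\alpha_i(0)^b\Big)_{0\le a,b<d}\qquad(\tau\in G)
\]
are distinct. The product of the differences of the numbers $s_\tau(0,0)$ is thus a non-zero polynomial in the $\lambda_{ab}$, of degree less than $g^2$. We may therefore fix integers $0\le\lambda_{ab}\le g^2$ for which \emph{the numbers $s_\tau(0,0)$, $\tau\in G$, are distinct}. By \eqref{eq:rootsize},
\begin{equation}\label{eq:ssize}
|s_\tau(w,z)|\le H^{O(1)}\qquad(|w|,|z|\le R).
\end{equation}
Also, $s(w,z)$ is real for real $w$ and $z$, because complex conjugation permutes the roots in the same way at all real points of $U$.

\begin{lemma}\label{degree}
For all but $O(1)$ points $w_0\in U$, each of the functions $z\mapsto s_\tau(w_0,z)$ has degree $g$ over $\C(z)$.
\end{lemma}

\begin{proof}
For $\tau\ne\tau'$, the function $w\mapsto s_\tau(w,0)-s_{\tau'}(w,0)$ is a non-zero element of $\cR(ed)$. By Lemma~\ref{functions}, the numbers $s_\tau(w_0,0)$ are distinct for all but $O(1)$ points $w_0$. An element $\sigma\in G$ maps the function $s_\tau(w_0,\cdot)\in\cR$ to $s_{\tau\sigma^{-1}}(w_0,\cdot)$. For such $w_0$, this function therefore has $g$ distinct conjugates.
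\end{proof}

\begin{lemma}\label{norm}
Let $B\in\Z[W,Z,S]$ be non-zero, with $\deg_SB<g$. Then
\[
\cN(B)=\prod_{\tau\in G}B\big(w,z,s_\tau(w,z)\big)
\]
is a non-zero element of $\Z[w,z]$. In particular $M(\cN(B))\ge1$.
\end{lemma}

\begin{proof}
Choose $w_0$ as in Lemma~\ref{degree} with $B(w_0,Z,S)\ne0$. Then no factor vanishes identically at $w=w_0$, so $\cN(B)\neq0$.

Consider an automorphism over $\Q(w,z)$ of the splitting field of $F(w,T)F(z,T)$. It permutes the $\alpha_i(w)$ by some $\sigma_1\in\Gamma$ and the $\alpha_i(z)$ by some $\sigma_2\in\Gamma$. The two copies of $\Omega$ contain the same field of constants $K$. Hence $\sigma_1$ and $\sigma_2$ agree on $K$, that is, $\sigma_1\sigma_2^{-1}\in G$. The automorphism sends $s_\tau$ to $s_{\sigma_1\tau\sigma_2^{-1}}$, and $\sigma_1\tau\sigma_2^{-1}\in G$ because $G$ is normal. So it permutes the factors of $\cN(B)$, and $\cN(B)\in\Q(w,z)$.

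Since $F$ is monic, $\cN(B)$ is integral over $\Z[w,z]$. This ring is integrally closed, and the lemma follows.
\end{proof}

The function $s$ is algebraic of degree $g$, but its expansions at integer points of the diagonal are rational. The next lemma combines this fact with Eisenstein's bound for the denominators.

\begin{lemma}\label{diagonal}
Let $n\in\Z\cap U$ and $\delta=\Delta(n)$. Then the Taylor series in $u$ of $s(n,n+\delta^2u)$ lies in $\Z[[u]]$.
\end{lemma}

\begin{proof}
Let $\cO=\Z[T]/(F(n,T))$ and let $\theta$ be the class of $T$. We have $\delta\ne0$ and $\delta=\beta F_T(n,\theta)$ for some $\beta\in\cO$. Taylor's formula gives
\[
F(n+\delta^2u,\theta+\delta y)=\delta F_T(n,\theta)\Big(y+\beta\big(u\Psi_1(u,y)+y^2\Psi_2(u,y)\big)\Big)
\]
with $\Psi_1,\Psi_2\in\cO[u,y]$. The equation $y=-\beta(u\Psi_1+y^2\Psi_2)$ has a solution $y\in u\cO[[u]]$, found by iteration. The homomorphism $\theta\mapsto\alpha_i(n)$ sends $\theta+\delta y$ to the Taylor series of $\alpha_i(n+\delta^2u)$, because $\alpha_i(n)$ is a simple root. Consequently
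\[
s(n,n+\delta^2u)=\operatorname{Tr}_{\cO/\Z}\Lambda(\theta,\theta+\delta y)\in\Z[[u]],
\]
where the trace is applied to each coefficient.
\end{proof}

\section{A Dirichlet-type theorem for algebraic functions}\label{sec:dirichlet}

Suppose that $\alpha_1$ is a real branch. In this section we construct simultaneous approximations to $\alpha_1(w),\dots,\alpha_1(w)^m$ that depend on a second variable $z$. We use the parameters
\[
\gamma=\frac{\eps}{8m},\qquad t=ed\cdot d!,\qquad N=\Big\lceil\frac{30mt}{\gamma}\Big\rceil,\qquad \rho=R^{\gamma/(16mN)},
\]
\[
X=Q^{m(1+4\gamma)},\qquad L=\Big\lceil\frac{3m\log Q}{\log R}\Big\rceil,\qquad D=NL.
\]
Note that $N=O(1)$, whereas $D$ grows with $Q$. Since $Q\ge R$, we have $D+L\le8mN\log Q/\log R$. Thus
\begin{equation}\label{eq:param}
D\ll\frac{\log Q}{\log H},\qquad \rho^{D+L}\le Q^{\gamma/2},\qquad 4\le\rho\le R/2.
\end{equation}
Given $B_0,\dots,B_m\in\Z[W,Z,S]$, put
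\[
P_i^\tau(w,z)=B_i\big(w,z,s_\tau(w,z)\big),\qquad E_i^\tau(w,z)=P_i^\tau(w,z)-\alpha_{\tau(1)}(w)^iP_0^\tau(w,z).
\]
We omit $\tau$ when it is the identity.

\begin{theorem}\label{dirichlet}
There are $B_0,\dots,B_m\in\Z[W,Z,S]$, not all zero, with
\begin{equation}\label{eq:degrees}
\deg_WB_i<N,\qquad\deg_ZB_i<D,\qquad\deg_SB_i<g,
\end{equation}
such that for $|w|,|z|\le\rho$ we have
\begin{equation}\label{eq:small}
|P_0(w,z)|\le XQ^\gamma,\qquad|E_i^\tau(w,z)|\le Q^{-1-2\gamma}\quad(1\le i\le m,\ \tau\in G).
\end{equation}
\end{theorem}

\begin{proof}
Let $\cV$ be the real vector space of functions in $\cR(N+t)$ that are real at the real points of $U$. We write its elements as functions of $w$ and give it the norm
\[
\|f\|=\max_{\tau\in G}\ \max_{|w|\le\rho}|(\tau f)(w)|.
\]
Since $\cV\cap\sqrt{-1}\,\cV=0$, Lemma~\ref{functions} gives $\dim_{\mathbb R}\cV\le g(N+2t)$.

Take any integer polynomials $B_i$ of height at most $X$ that satisfy \eqref{eq:degrees}, and expand
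\[
E_i(w,z)=\sum_{l\ge0}E_{il}(w)z^l.
\]
For $b<g$ and $i\le m$, the Taylor coefficients in $z$ of $\alpha_1(w)^is(w,z)^b$ are complex polynomials in $\alpha_1(w),\dots,\alpha_d(w)$ of degree at most $dg$. They therefore lie in $\cR(t)$. They are also real for real $w$. Hence $E_{il}\in\cV$. Moreover, $\tau E_{il}$ is the coefficient of $z^l$ in $E_i^\tau$.

Each $E_i^\tau$ is a sum of $O(D)$ terms $z^jf(w,z)$ with $j<D$. By \eqref{eq:rootsize} and \eqref{eq:ssize}, these satisfy $|f|\le XH^{O(1)}$ for $|w|,|z|\le R$. Since $C$ is large, we have $DH^{O(1)}\le Q^{\gamma/4}$. Cauchy's inequality now gives
\begin{equation}\label{eq:cauchy}
\|E_{il}\|\le XQ^{\gamma/4}\min\{1,R^{D-l}\}.
\end{equation}
In the same way $|P_0|\le XQ^{\gamma/4}\rho^D$ for $|w|,|z|\le\rho$. So the first inequality in \eqref{eq:small} holds automatically.

We now apply the pigeonhole principle. Put $\nu=(m+1)(1+4\gamma)$, so that $\nu\le3m$, and put $\omega=Q^{-1-3\gamma}$. The number of tuples $(B_0,\dots,B_m)$ satisfying \eqref{eq:degrees}, with integer coefficients in $[0,X]$, exceeds
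\[
X^{(m+1)gND}=Q^{mgND\nu}.
\]
To each tuple attach the point $(E_{il})_{1\le i\le m,\,0\le l<D+L}$ of $\cV^{m(D+L)}$, with the maximum norm. This space has dimension
\[
k\le mgND\Big(1+\frac1N\Big)\Big(1+\frac{2t}N\Big)\le mgND\Big(1+\frac{\gamma}{6m}\Big).
\]
By \eqref{eq:cauchy}, all the points lie in the ball of radius $XQ^{\gamma/4}$. Comparing volumes, a subset of this ball with mutual distances greater than $\omega$ has at most
\[
\big(1+2XQ^{\gamma/4}/\omega\big)^k\le Q^{(\nu-\gamma/2)k}\le Q^{mgND\nu}
\]
elements. The last step uses $\nu\le3m$. Hence two different tuples give points at distance at most $\omega$. Their difference is a non-zero tuple of height at most $X$ for which
\[
\|E_{il}\|\le\omega\qquad(1\le i\le m,\ 0\le l<D+L).
\]

For the remaining coefficients we use \eqref{eq:cauchy}. We have $R^L\ge Q^{3m}\ge XQ^{\gamma/4}/\omega$, and so $\|E_{il}\|\le\omega R^{D+L-l}$ for $l\ge D+L$. Summing the Taylor series and using \eqref{eq:param}, we obtain
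\[
|E_i^\tau(w,z)|\le(D+L+2)\,\omega\,\rho^{D+L}\le Q^{-1-2\gamma}\qquad(|w|,|z|\le\rho).\qedhere
\]
\end{proof}

Fix polynomials $B_i$ as in Theorem~\ref{dirichlet}. We next show that the approximations they define are non-degenerate.

\begin{proposition}\label{independent}
For all but $O(1)$ points $w_0\in U$, the functions
\[
P_0(w_0,\cdot),\dots,P_m(w_0,\cdot)
\]
are linearly independent over $\C$.
\end{proposition}

\begin{proof}
First, $B_0\ne0$. Otherwise $B_i\ne0$ for some $i\ge1$, and $P_i^\tau=E_i^\tau$ for all $\tau$. By \eqref{eq:small} we would have $|\cN(B_i)|<1$ on the unit torus, contrary to Lemma~\ref{norm}.

Let $\mathbf B(W)$ be the matrix with $m+1$ rows whose $i$th row lists the coefficients of $B_i$ as a polynomial in $Z$ and $S$. Its entries are polynomials in $W$ of degree less than $N$. We claim that it has rank $m+1$ over $\C(W)$.

Suppose not. Then Cramer's rule gives a non-trivial relation $\sum_iv_i(W)B_i=0$, where the $v_i$ are polynomials of degree at most $mN$. Normalise it so that $\max_iH(v_i)=1$. For every $\tau\in G$ we get
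\[
P_0^\tau(w,z)\sum_{i=0}^mv_i(w)\alpha_{\tau(1)}(w)^i=-\sum_{i=1}^mv_i(w)E_i^\tau(w,z).
\]
On the unit torus the right-hand side is $O(Q^{-1})$. Multiply these identities over $\tau\in G$. Since $G$ is transitive, the product of the left-hand sides is $\cN(B_0)\Pi^{g/d}$, with $\Pi$ as in Lemma~\ref{resultant}. Lemmas~\ref{resultant} and~\ref{norm} now give
\[
H^{-O(1)}\le M(\cN(B_0))\,M(\Pi)^{g/d}\ll Q^{-g}.
\]
This is impossible for $Q\ge H^C$ with $C$ large, and the claim follows.

Thus $\mathbf B(W)$ has a non-zero minor of order $m+1$. Its degree is at most $(m+1)N=O(1)$. Let $w_0$ avoid the zeros of this minor and the exceptional points of Lemma~\ref{degree}. If $a_0,\dots,a_m\in\C$ are not all zero, then $\sum_ia_iB_i(w_0,Z,S)$ is a non-zero polynomial of degree less than $g$ in $S$. By Lemma~\ref{degree}, it does not vanish identically on substituting $Z=z$ and $S=s(w_0,z)$.
\end{proof}

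\section{Proof of Theorem \ref{gap}}\label{sec:gap}

Put $c=\eta\gamma/(32mN)$. Then $H^c=\rho^{1/2}$, and so $H^c+1\le\rho$. There are at most $d$ real branches. It therefore suffices to fix one of them, say $\alpha_1$, and to count the integers $|n|\le H^c$ that are $Q$-exceptional with the root $\alpha_1(n)$. We use the functions constructed in \S\ref{sec:dirichlet} and discard the $O(1)$ integers excluded by Proposition~\ref{independent}. Let $\mathcal E$ be the set of those that remain.

\medskip
\noindent\emph{Each $n\in\mathcal E$ gives a zero of high order.} Let $A=\sum_{i=0}^ma_iT^i$ be a polynomial showing that $n$ is $Q$-exceptional, and define
\[
\Phi_n(z)=\sum_{i=0}^ma_iP_i(n,z)=A(\alpha_1(n))\,P_0(n,z)+\sum_{i=1}^ma_iE_i(n,z).
\]
By Proposition~\ref{independent}, $\Phi_n$ is not identically zero. Since $\eps=8m\gamma$, the bounds \eqref{eq:small} give
\begin{equation}\label{eq:phi}
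|\Phi_n(z)|\le Q^{-m-\eps}XQ^\gamma+mQ^{-2\gamma}\le(m+1)Q^{-2\gamma}\qquad(|z-n|\le1).
\end{equation}
Write $\Phi_n(n+u)=\sum_k\phi_ku^k$. By Lemma~\ref{diagonal}, $\Delta(n)^{2k}\phi_k$ is an integer for every $k$. Choose a positive constant $b_0=O(1)$ such that $|\Delta(z)|\le H^{b_0}$ for $|z|\le R$, and put
\[
\mu=\Big\lfloor\frac{\gamma\log Q}{2b_0\log H}\Big\rfloor.
\]
For $k\le\mu$, Cauchy's inequality and \eqref{eq:phi} give
\[
|\Delta(n)^{2k}\phi_k|\le(m+1)Q^{-\gamma}<1.
\]
As $\Delta(n)\ne0$, it follows that $\phi_k=0$. Hence
\begin{equation}\label{eq:order}
\operatorname{ord}_{z=n}\Phi_n>\mu.
\end{equation}

\medskip
\noindent\emph{There are few such zeros.} We may assume that $\mathcal E$ is non-empty. Let $\cW$ be the complex span of the functions $\Phi_n$ with $n\in\mathcal E$, and let $r=\dim\cW$. Write
\[
B_i=\sum_{a<N}\sum_{b<g}p_{iab}(Z)\,W^aS^b.
\]
For fixed $n$ and $b<g$, the function $z\mapsto s(n,z)^b$ lies in $\cR(t)$. Therefore
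\[
\cW\subset\sum_{i,a,b}p_{iab}(z)\,\cR(t)\subset\cR(D+t).
\]
In particular $r\le(m+1)gN(gt+1)=O(1)$, however large $D$ is.

Let $f_1,\dots,f_r$ be a basis of $\cW$, and consider
\[
\mathrm{Wr}=\det\big(\partial^{\,j-1}f_i\big)_{1\le i,j\le r}.
\]
This is $\Delta^{r(r-1)/2}$ times the ordinary Wronskian of linearly independent holomorphic functions, so it is non-zero. By Lemma~\ref{functions}, it lies in $\cR\big(r(D+t)+r^2\deg\Delta\big)$. It therefore has $O(D)$ zeros in $U$, counted with multiplicity.

A change of basis multiplies $\mathrm{Wr}$ by a non-zero constant. For $n\in\mathcal E$, choose a basis that contains $\Phi_n$. Then \eqref{eq:order} shows that
\[
\operatorname{ord}_{z=n}\mathrm{Wr}\ge\mu-r\gg\frac{\log Q}{\log H},
\]
because $Q\ge H^C$ and $C$ is large. Summing over $n\in\mathcal E$ and using \eqref{eq:param}, we find that
\[
|\mathcal E|\,\frac{\log Q}{\log H}\ll D\ll\frac{\log Q}{\log H}.
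\]
Thus $|\mathcal E|=O(1)$, which proves the theorem. \qed

\section{Proof of Theorems \ref{mainroth}--\ref{family}}

In this section implied constants depend only on $d$, $e$ and $\eps$. We may assume that $H$ is large, since for bounded $H$ each statement becomes trivial on increasing $C$.

\begin{proof}[Proof of Theorem \ref{family}]
Let $a(Z)$ be the leading coefficient of $F$ with respect to $T$, and put
\[
\tilde F(Z,T)=a(Z)^{d-1}F\big(Z,T/a(Z)\big)\in\Z[Z,T].
\]
This polynomial is monic in $T$, is irreducible over $\C$, and has degree at most $de$ in $Z$. There is $b_1=O(1)$, with $b_1\ge1$, such that $\tilde F(n_0+Z,T)$ has height at most $H^{b_1}$ for all integers $|n_0|\le H$.

Discard the integers $n$ with $a(n)=0$, and those within $H^{1/2}$ of a complex zero of the discriminant of $\tilde F$. There are $O(H^{1/2})$ of these. Let $\mathcal I$ be the set of the remaining integers in $[-H,H]$.

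For each $n_0\in\mathcal I$, Theorem~\ref{gap} applies to $\tilde F(n_0+Z,T)$, with $H^{b_1}$, $de$ and $\eps/2$ in place of $H$, $e$ and $\eps$, and with $\eta=1/(2b_1)$. Let $c\le1/2$ be an admissible exponent in that theorem. A maximal $H^c$-separated subset of $\mathcal I$ has $O(H^{1-c})$ elements, and the intervals of radius $H^c$ around them cover $\mathcal I$. Hence, if $C$ is large, then for every $Q'\ge H^C$
\begin{equation}\label{eq:count}
\#\{n\in\mathcal I: n\text{ is $Q'$-exceptional for $\tilde F$ and $\eps/2$}\}\ll H^{1-c}.
\end{equation}

Choose $\kappa>0$, depending only on $m$ and $\eps$, such that
\[
(1+\kappa)^2(m+\eps/2)\le m+\eps-\kappa,
\]
and put $Q_j=Q^{(1+\kappa)^j}$ for $j\ge0$. Suppose that $n\in\mathcal I$, that $\alpha$ is a real root of $F(n,T)$, and that $A$ solves \eqref{eq:schmidt} with $Q\le H(A)\le Q^2$. Then $\tilde\alpha=a(n)\alpha$ is a real root of $\tilde F(n,T)$. Let
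\[
\tilde A(T)=a(n)^mA\big(T/a(n)\big)\in\Z[T].
\]
For large $C$ we have $|a(n)|^m\le Q^\kappa\le H(A)^\kappa$, and so
\[
H(\tilde A)\le H(A)^{1+\kappa},\qquad|\tilde A(\tilde\alpha)|\le H(A)^{-m-\eps+\kappa}.
\]
Let $j$ be least with $Q_j\ge H(A)^{1+\kappa}$. Then $1\le j\ll1$ and $Q_j\le H(A)^{(1+\kappa)^2}$. By the choice of $\kappa$ we get $|\tilde A(\tilde\alpha)|\le Q_j^{-m-\eps/2}$. Thus $n$ is counted in \eqref{eq:count} for one of $O(1)$ values $Q'=Q_j$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainschmidt}]
Let $c_1$ and $C_1\ge2$ be constants for which Corollary~\ref{window} holds, and put $c=c_1/2$. Apply the corollary with $Q=H^{2^jC_1}$ for all integers $0\le j\le H^c/\log2$. The ranges $[Q,Q^2]$ then cover $[H^{C_1},\exp\exp(H^c)]$. The total number of excluded $\alpha$ is
\[
\ll H^c\cdot H^{d+1-c_1}=H^{d+1-c}.
\]
Every other $\alpha$ satisfies $|A(\alpha)|>H(A)^{-m-\eps}$ whenever $H^{C_1}\le H(A)\le\exp\exp(H^c)$.

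It remains to treat $H(A)<H^{C_1}$. Since $\deg A<d$, the resultant of $A$ and the minimal polynomial of $\alpha$ is a non-zero integer. This gives Liouville's bound
\[
|A(\alpha)|\ge\big(H\cdot H(A)\big)^{-O(1)}\ge H^{-C}
\]
for a suitable $C$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainroth}]
We may assume that $|\alpha-p/q|\le1$. Since $|\alpha|\le H+1$, the polynomial $A=qT-p$ has $H(A)\le(H+2)q$. Let $c_2$ and $C_2$ be the constants of Theorem~\ref{mainschmidt} for $m=1$, and put $c=c_2/2$. If $H$ is large and $q\le\exp\exp(H^c)$, then $H(A)\le\exp\exp(H^{c_2})$. Hence, for $\alpha$ outside the exceptional set of that theorem,
\[
\Big|\alpha-\frac pq\Big|=\frac{|A(\alpha)|}{q}\ge H^{-C_2}(H+2)^{-1-\eps}q^{-2-\eps}\ge H^{-C_2-4}q^{-2-\eps}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMZ} F. Amoroso, D. Masser and U. Zannier, \emph{Pencils of norm form equations and a conjecture of Thomas, II}, arXiv:2609.09995.

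\bibitem{Bad} D. Badziahin, \emph{Distance between cubics and rationals}, Results Math. 81 (2026), Paper No. 58.

\bibitem{Baker} A. Baker, \emph{Rational approximations to $\sqrt[3]{2}$ and other algebraic numbers}, Quart. J. Math. Oxford (2) 15 (1964), 375--383.

\bibitem{Bom} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. 148 (1982), 255--296.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{Chu} G. V. Chudnovsky, \emph{The Thue--Siegel--Roth--Schmidt theorem for values of algebraic functions}, Proc. Japan Acad. Ser. A 59 (1983), 281--284.

\bibitem{DR} H. Davenport and K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika 2 (1955), 160--167.

\bibitem{EF} J.-H. Evertse and R. G. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. (2) 177 (2013), 513--590.

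\bibitem{Faye} B. Faye, \emph{Thue equations over $\Q$ and imaginary quadratic fields: small solutions, failures of the integral Hasse principle and the $100\%$ conjecture on average}, arXiv:2612.07466.

\bibitem{Fel} N. I. Feldman, \emph{An effective refinement of the exponent in Liouville's theorem}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 973--990.

\bibitem{FR} S. Fischler and T. Rivoal, \emph{Rational approximations to values of $E$-functions}, preprint, 2023.

\bibitem{Lang} S. Lang, \emph{Introduction to Transcendental Numbers}, Addison-Wesley, 1966.

\bibitem{Mac} F. S. Macaulay, \emph{The Algebraic Theory of Modular Systems}, Cambridge University Press, 1916.

\bibitem{Osg} C. F. Osgood, \emph{Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory 21 (1985), 347--389.

\bibitem{Roth} K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika 2 (1955), 1--20.

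\bibitem{RV} M. Ru and P. Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. 127 (1997), 51--65.

\bibitem{Schmidt} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.

\bibitem{Sie} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss. Phys.-Math. Kl. (1929), no. 1.

\bibitem{Voj} P. Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. 118 (1996), 989--996.

\end{thebibliography}

\end{document}
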